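\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Universal melting rates at the quadratic singularities of the thin Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thin Stefan problem, in which a sheet of ice melts on top of a body of water, near its quadratic singular points. These are the points where a floe disappears or a strip of ice breaks. In every dimension, and without any symmetry, we determine the exact size and shape of the ice at time $t$ before the singularity. If the blow-up has rank $k\ge2$, the cross-sections of the ice are asymptotic to an explicit ellipsoid of size $\sqrt t\,|\log t|^{-1/(k-1)}$. If it has rank one, they are asymptotic to an interval of half-length
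$$4e^{-(1+\gamma)/2}\sqrt t\,e^{-\sqrt{|\log t|/2}},$$
where $\gamma$ is Euler's constant. We also obtain the exact decay of the temperature, the sharp rate of convergence to the blow-up, and uniqueness of the second blow-up.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The thin Stefan problem is the time-monotone parabolic Signorini problem
\begin{equation}\label{eq:stefan}
\begin{cases}
U_t-\Delta U=0,\quad U_t>0&\text{in }Q_1\cap\{y>0\},\\
\min\{U-\varphi,\,-U_y\}=0&\text{on }Q_1\cap\{y=0\}.
\end{cases}
\end{equation}
Here $x=(x',y)\in\R^n\times\R$ with $n\ge1$, $Q_r=B_r\times(-r^2,0]$, the obstacle $\varphi(x')$ is of class $C^4$, and $U$ is extended evenly in $y$. The problem describes a layer of ice on the surface $\{y=0\}$ of a lake \cite{CCT}. The temperature of the water is $U_t$, the surface density of the ice is $-U_y$, and $\varphi$ encodes the initial distribution of ice. At time $t$ the ice occupies
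\[
\Lambda(t)=\{x':U(x',0,t)=\varphi(x')\}.
\]

By \cite{DGPT,CCT}, for $C^{4,\alpha}$ obstacles every singular point of the melting front is either cubic or quadratic. At a cubic point the blow-up vanishes on all of $\{y=0\}$, and it is approached at a power rate. At a quadratic point the ice has density zero. This paper is about the quadratic points. We say that the origin is one if
\[
v_0=U-\varphi(x')+\tfrac12y^2\big(\Delta\varphi(0)+\nabla\Delta\varphi(0)\cdot x'\big)
\]
satisfies
\begin{equation}\label{eq:quad}
v_0(x,t)=p(x)+o(|x|^2+|t|),\qquad p(x)=x'\cdot Ax'-(\tr A)y^2,
\end{equation}
for a symmetric matrix $A\ge0$, $A\ne0$. Let $k$ be the rank of $A$. We choose coordinates $x'=(\xi,z)\in\R^k\times\R^{n-k}$ in which $x'\cdot Ax'=\sum_{i=1}^ka_i\xi_i^2$. For $k=n$ a floe shrinks to a point, and for $k<n$ the ice collapses onto the $z$-plane.

The expansion \eqref{eq:quad} shows that the width of the ice at time $-t$ is $o(\sqrt t)$, but it does not say how much smaller it is. For the classical Stefan problem this is the question raised by M. A. Herrero and J. J. L. Vel\'azquez in \cite{HV}. We answer it for \eqref{eq:stefan} at every quadratic point.

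When $k\ge2$ the answer involves an ellipsoid. For $e_1,\dots,e_k>0$ put
\begin{equation}\label{eq:I}
D(s)=\Big(s\prod_{i=1}^k(e_i^2+s)\Big)^{1/2},\qquad I_0=\int_0^\infty\frac{ds}{D(s)},\qquad I_i=\int_0^\infty\frac{ds}{(e_i^2+s)D(s)}.
\end{equation}
There is exactly one choice of the $e_i$ with $I_i=a_i$ for all $i$ (see Section \ref{sec:app}). We fix it and write $E=\{\xi:\sum\xi_i^2/e_i^2\le1\}$. When $k=1$ we set $E=[-1,1]$.

\begin{theorem}\label{thm:main}
Let $U$ solve \eqref{eq:stefan} and let the origin be a quadratic point of rank $k$. Define
\[
g(t)=\begin{cases}
c_A\sqrt t\,|\log t|^{-\frac1{k-1}},&k\ge2,\\[2pt]
4e^{-(1+\gamma)/2}\sqrt t\,e^{-\sqrt{|\log t|/2}},&k=1,
\end{cases}
\qquad
c_A=\left(\frac{(4\pi)^{(k+1)/2}I_0}{(k-1)|S^k|}\right)^{\frac1{k-1}},
\]
where $\gamma$ is Euler's constant. There is $r_0>0$ such that, for all $\delta\in(0,1)$ and $R\ge1$,
\[
(1-\delta)g(t)E\subset\{\xi:\ |\xi|<r_0,\ (\xi,z)\in\Lambda(-t)\}\subset(1+\delta)g(t)E
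\]
whenever $t>0$ is small enough and $|z|\le R\sqrt t$.
\end{theorem}

For $k=1$ the law does not depend on the solution at all. For $k\ge2$ the shape depends on $A$ but the size does not, in the sense that the capacity of $c_AE$ in $\R^{k+1}$ is always $2(4\pi)^{(k+1)/2}/(k-1)$. For example, in the physical case $n=2$ a floe with $a_1=a_2$ is asymptotic to a disc of radius $2\pi^{3/2}\sqrt t/|\log t|$.

The temperature and the next term of \eqref{eq:quad} are also determined.

\begin{theorem}\label{thm:temp}
Under the same assumptions, put $\tau=|\log r^2|$ and
\[
\Theta(r)=\begin{cases}
I_0c_A^2\,\tau^{-\frac2{k-1}},&k\ge2,\\[2pt]
8a_1e^{-1-\gamma}\sqrt{2\tau}\,e^{-\sqrt{2\tau}},&k=1.
\end{cases}
\]
As $r\to0$, we have $\sup_{Q_r}U_t=(1+o(1))\Theta(r)$, and $\sup_{Q_r}|v_0-p|$ is comparable to $r^2\Theta(r)$. Moreover,
\[
\frac{U_t(rx,r^2t)}{\Theta(r)}\to1,\qquad
\frac{(v_0-p)(rx,r^2t)}{r^2\Theta(r)}\to t+\frac{|\xi|^2+y^2}{2(k+1)}
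\]
locally uniformly in $\{(\xi,y)\ne0,\ t\le0\}$.
\end{theorem}

We now review earlier work and then sketch the proof.

\subsection{Existing literature}

The regularity theory of the parabolic Signorini problem goes back to work of I. Athanasopoulos, N. Uraltseva and A. Arkhipova; see \cite{AU}. D. Danielli, N. Garofalo, A. Petrosyan and T. To \cite{DGPT} proved optimal regularity, and uniqueness of the blow-up at points where the contact set has density zero. W. Shi \cite{S} obtained a modulus of convergence at such points, and V. Arya and W. Shi \cite{AS} treated variable coefficients.

The closest work on \eqref{eq:stefan} is that of M. Carducci, R. Colombo and C. Torres-Latorre \cite{CCT}, which builds on the analysis of the classical problem by A. Figalli, X. Ros-Oton and J. Serra \cite{FRS}. They show that the melting time is $C^1$, bound the size of the singular set, and prove that every second blow-up at a quadratic point is a caloric polynomial of degree two. Theorem \ref{thm:temp} identifies this polynomial and its amplitude. To our knowledge, no melting rate was known for \eqref{eq:stefan}, even for radial solutions or for $n=1$.

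More is known for the classical Stefan problem. Radial solutions with logarithmically corrected rates were constructed in \cite{HV} and by M. Had\v zi\'c and P. Rapha\"el \cite{HR}, and nonradial behaviors were catalogued in \cite{AHV}. D. Kriventsov and G. S. Weiss \cite{KW} proved that radial solutions with one or two phases follow the rate of \cite{HV}. Without symmetry, G. Fioravanti, X. Ros-Oton and C. Torres-Latorre \cite{FRT} obtained upper and lower bounds in the one-phase problem. Z. Long \cite{L} recently found the exact asymptotics of the temperature there at all ranks at least two, and the ellipsoidal contact profile at full rank.

Our rates at rank $k$ correspond to the classical ones at rank $k+1$. In particular the logarithmic regime covers all quadratic points of the thin problem, including the top stratum. The classical results do not apply to \eqref{eq:stefan}, where the source is a singular measure and $U$ is not $C^{1,1}$.

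\subsection{Ideas from the proof}

At time $-r^2$ there are two length scales. At the outer scale $r$, the ice is too thin to be seen, and $v_0-p$ is close to a quadratic caloric polynomial. We record this polynomial by its time derivative $\beta$ and by its Hessian $\beta P$ in $z$. At a much smaller inner scale, each cross-section is close to a stationary solution, whose size is dictated by $\beta$ and $P$. The mass of ice in turn drives $\beta$ and $P$, so we obtain a closed ODE system up to small errors.

Two points need care. The first is that the temperature must control all other quadratic terms. We deduce this from a semiconvexity bound and Monneau's monotonicity formula. The second is that for $k=1$ the leading-order system neither determines the constant in $g$ nor shows that $P\to0$. We get the next order by testing the equation against explicit logarithmic kernels whose pole lies in the ice. Far along the $z$-plane the pole may leave the ice, but the resulting error has a favorable sign.

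Evaluating a potential on the free boundary to obtain an ODE is the method of Y. Li, S. Lin, G. S. Weiss and C. Xie \cite{LLWX}, used for heat potentials in \cite{KW}. Lemma \ref{lem:log} is a Gaussian-averaged form of that step. Projection onto the neutral Hermite modes is standard in the study of blow-up; see \cite{FK}.

Section \ref{sec:prelim} fixes notation, and Section \ref{sec:pde} contains the estimates at the outer scale. The potential identities are derived in Section \ref{sec:rep} and evaluated in Section \ref{sec:pot}. Section \ref{sec:ode} integrates the ODE. The stationary solutions are computed in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Solutions are taken in the usual class \cite{DGPT}: $U$ is continuous and, up to $\{y=0\}$ from either side, $\nabla U$ is locally H\"older continuous and $U_t,D^2U$ are locally in $L^2$. Constants may depend on $U$. We write
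\[
N=k+1,\qquad m=n-k,\qquad X=(\xi,y)\in\R^N,
\]
and list the variables as $x=(X,z)$ when convenient. We call $\{X=0\}$ the \emph{spine}. If $m=0$, all terms involving $z$ are absent.

Let $\chi\ge0$ be a smooth radial cutoff, equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$, and put $v=\chi v_0$. On $\R^{n+1}\times[-1/2,0]$ the functions $v$ and $\nabla v$ are bounded, and
\begin{equation}\label{eq:v}
v_t-\Delta v=f+\lambda\,\delta_{\{y=0\}},\qquad v\ge0,\quad\lambda\ge0,\quad v\lambda=0\quad\text{on }\{y=0\}.
\end{equation}
Here $\lambda=-2v_y(x',0+,t)$ and $|f|\le C|x|^2$. In $B_{1/2}$ we have $f=\Delta\varphi(x')-\Delta\varphi(0)-\nabla\Delta\varphi(0)\cdot x'$, which is $C^2$ and independent of time. The rescalings
\[
v_r=r^{-2}v(rx,r^2t),\qquad\lambda_r=r^{-1}\lambda(rx',r^2t),\qquad f_r=f(rx,r^2t)
\]
also satisfy \eqref{eq:v}. By \eqref{eq:quad}, $|v|\le C(|x|^2+|t|)$ and $v_r\to p$ locally uniformly. Hence the contact sets of $v_r$ locally approach the spine.

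We use four standard facts.
\begin{enumerate}
\item If $v^1$ solves \eqref{eq:v} with data $f^1$, and $v^2$ is continuous, nonnegative on $\{y=0\}$ and satisfies $(\partial_t-\Delta)v^2\ge f^2$, then $(\partial_t-\Delta)(v^1-v^2)_+\le|f^1-f^2|$. Indeed, $\lambda^1=0$ where $v^1>v^2$.
\item If $h\ge0$ and $(\partial_t-\Delta)h\le M_0$ in $Q_1$, with $M_0\ge0$, then $\sup_{Q_{1/2}}h\le C(\|h\|_{L^1(Q_1)}+M_0)$.
\item For some $\alpha>0$, solutions of \eqref{eq:v} in $Q_1$ satisfy $\|\nabla v\|_{C^\alpha(Q_{1/2}\cap\{y>0\})}\le C(\|v\|_{L^\infty(Q_1)}+\|f\|_{L^\infty(Q_1)})$ \cite{AU,DGPT}.
\item A locally bounded function that is caloric off the spine extends calorically across it, since $N\ge2$. An ancient caloric function of polynomial growth is a polynomial.
\end{enumerate}

Let $u=U_t$, which equals $v_t$ in $Q_{1/2}$. By (1), the nonnegative function $U(x,t)-U(x,t-h)$ is subcaloric, and it is $O(h)$ in $L^1_{\rm loc}$. So by (2), $u$ is bounded and subcaloric in $Q_{1/2}$. It is caloric off the contact set, and Hopf's lemma gives
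\begin{equation}\label{eq:hopf}
u\ge c_1|y|\quad\text{in }Q_{1/2},\qquad c_1>0.
\end{equation}
Also, $\lambda$ is nonincreasing in time in $Q_{1/2}$. To see this, let $\lambda(x',t)>0$ and $s<t$. Then $v(\cdot,s)\le v(\cdot,t)$, with equality at $(x',0)$, and we compare the normal derivatives there.

Finally we introduce similarity variables. Let $G(x,s)$ be the heat kernel on $\R^{n+1}$ and $G=G(\cdot,1)$. The inner product and norm of $L^2(G\,dx)$ are written $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and functions of $(x,t)$ are evaluated at $t=-1$ in these expressions. Put
\[
r=e^{-\tau/2},\qquad V(x,\tau)=v_r(x,-1),\qquad L=\Delta-\tfrac12x\cdot\nabla.
\]
A dot denotes $d/d\tau$. The operator $L$ is symmetric in $L^2(G\,dx)$, $(L+1)p=0$, and
\begin{equation}\label{eq:V}
\dot V=(L+1)V+F+\lambda_r(x',-1)\,\delta_{\{y=0\}},\qquad|F|\le Ce^{-\tau}|x|^2.
\end{equation}

\section{PDE estimates on the temperature and the solution}\label{sec:pde}

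The aim of this section is Proposition \ref{prop:outer}, which bounds $v-p$ by the temperature. Let $r_1=1/8$ and
\[
b(r)=\sup_{Q_r\setminus\{y=0\}}u\quad(r\le r_1),\qquad b(r)=b(r_1)\quad(r\ge r_1).
\]
By \eqref{eq:hopf}, $b(r)\ge c_1r$ for $r\le r_1$.

\subsection{The temperature varies slowly}

\begin{lemma}\label{lem:slow}
As $r\to0$, we have $b(r)\to0$ and $u(rx,r^2t)/b(r)\to1$ locally uniformly in $\{X\ne0,\ t\le0\}$. Moreover, $b(Rr)\le CR^{1/2}b(r)$ for all $r>0$ and $R\ge1$.
\end{lemma}

\begin{proof}
Call a sequence $r_j\to0$ \emph{good} if $b(Rr_j)\le CR^{3/2}b(r_j)$ for some $C$, all $j$ and all $R\ge1$. Along a good sequence, $u_j=u(r_jx,r_j^2t)/b(r_j)$ converges off the spine, up to a subsequence, to a caloric function. By (4) the limit is affine. It is nonnegative, so it is a constant $\kappa$. The subcaloric functions $(u_j-\kappa)_+$ tend to zero in $L^1_{\rm loc}$, and so locally uniformly by (2). Thus $b(Rr_j)/b(r_j)\to\kappa$ for every $R>0$, and taking $R=1$ gives $\kappa=1$.

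Now let $r_j\to0$ be arbitrary. Choose $s_j\ge r_j$ with
\begin{equation}\label{eq:select}
b(s)s^{-3/2}\le2b(s_j)s_j^{-3/2}\quad\text{for all }s\ge r_j.
\end{equation}
Since $b$ is bounded and $b(r_j)r_j^{-3/2}\to\infty$, we have $s_j\to0$. The sequence $s_j$ is good, so $b(s_j/4)/b(s_j)\to1$. This contradicts \eqref{eq:select} with $s=s_j/4$ unless $s_j<4r_j$ for large $j$. Hence $b(s_j)\le2b(r_j)$ for large $j$, and \eqref{eq:select} shows that $r_j$ is good.

This proves the convergence of $u$, and also that $b(2r)/b(r)\to1$. Iterating the latter gives the growth bound. Finally, at a point with $y\ne0$ we have $v_r(x,0)-v_r(x,-1)=(1+o(1))b(r)$, and the left side tends to zero.
\end{proof}

\subsection{Semiconvexity and monotonicity}

The next proof uses a quadratic barrier that is customary in proofs of directional monotonicity; compare \cite{ACS}.

\begin{lemma}\label{lem:semi}
There is $K_0$ such that $\partial_{ee}v\ge-K_0u$ in $Q_{r_1}\setminus\{y=0\}$ for all unit vectors $e$ tangent to $\{y=0\}$.
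\end{lemma}

\begin{proof}
For small $h>0$ set
\[
D_h=\frac{v(x+he,t)+v(x-he,t)-2v(x,t)}{h^2},\qquad T_h=\frac{v(x,t+h^2)-v(x,t)}{h^2}.
\]
Apply (1) to $v$ and the mean of its two spatial translates. As $f\in C^2$, we get $(\partial_t-\Delta)(D_h)_-\le C$. Since $D_h$ is bounded in $L^2$, (2) gives $D_h\ge-C_0$ in $Q_{1/3}$.

Let $\Psi=D_h+K_0T_h$ in $Q_{1/3}\cap\{t\le-h^2\}$. By \eqref{eq:hopf}, $\Psi\ge-C_0+K_0c_1|y|$. On the contact set of $v$ we have $\Psi\ge0$. Off the contact set, $v$ has no singular source and its translates have nonnegative ones, so $(\partial_t-\Delta)\Psi\ge-C_1$ with $C_1$ independent of $K_0$.

Fix $(x_0,t_0)\in Q_{1/8}$ with $t_0\le-h^2$. In the cylinder $\{|x'-x_0'|<\frac18,\ |y|<\frac18,\ t_0-\frac1{64}<t\le t_0\}$ consider
\[
\Psi+64C_0\big(|x'-x_0'|^2+t_0-t\big)-C_2y^2,\qquad 2C_2=64C_0(2n+1)+C_1.
\]
This function is supercaloric off the contact set and nonnegative on it. It is also nonnegative on the parabolic boundary if $K_0c_1\ge C_2+8C_0$. By the minimum principle $\Psi(x_0,t_0)\ge0$, and we let $h\to0$.
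\end{proof}

Let $\mathcal P$ be the set of polynomials $x'\cdot A'x'-(\tr A')y^2$ with $A'\ge0$. The following is a form of the Weiss and Monneau formulas of \cite{DGPT}. We include the proof because we need a constant independent of the polynomial.

\begin{lemma}\label{lem:monneau}
For all $p'\in\mathcal P$ and $0<r'<r\le r_1$,
\begin{equation}\label{eq:monneau}
\|v_{r'}-p'\|\le\|v_r-p'\|+Cr^2,
\end{equation}
with $C$ independent of $p'$. Also, for $r\le r_1/2$,
\begin{equation}\label{eq:sup}
\sup_{Q_r}|v-p|\le Cr^2\big(\|v_{2r}-p\|+r^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal W(V)=\|\nabla V\|^2-\|V\|^2$. Equation \eqref{eq:V} is the forced gradient flow of $\mathcal W/2$ on the convex set $\{V\ge0\text{ on }\{y=0\}\}$. The chain rule for convex functionals \cite[Lemme 3.3]{B} gives
\[
\tfrac{d}{d\tau}\mathcal W(V)=-2\langle\dot V-F,\dot V\rangle\le\tfrac12\|F\|^2\le Ce^{-2\tau}.
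\]
We also have $\frac12\frac d{d\tau}\|V\|^2=-\mathcal W(V)+\langle F,V\rangle$. Since $\|V\|$ is bounded, $\limsup_{\tau\to\infty}\mathcal W(V)\ge0$. Therefore $\mathcal W(V)\ge-Ce^{-2\tau}$.

Since $(L+1)p'=0$, we have $\mathcal W(V-p')=\mathcal W(V)$. On $\{y=0\}$ we have $\lambda_r(V-p')=-\lambda_rp'\le0$. So
\[
\tfrac12\tfrac d{d\tau}\|V-p'\|^2\le Ce^{-2\tau}+Ce^{-\tau}\|V-p'\|.
\]
The derivative of $(\|V-p'\|^2+e^{-2\tau})^{1/2}$ is thus at most $Ce^{-\tau}$, which gives \eqref{eq:monneau}.

By (1), $(\partial_t-\Delta)|v-p|\le C|x|^2$. Hence for $(x,t)\in Q_r$,
\[
|v-p|(x,t)\le\int|v-p|(\bar x,-4r^2)\,G(x-\bar x,t+4r^2)\,d\bar x+Cr^4.
\]
As $\int G(x-\bar x,t+4r^2)^2/G(\bar x,4r^2)\,d\bar x\le C$, the Cauchy--Schwarz inequality gives \eqref{eq:sup}.
\end{proof}

\subsection{The temperature controls the solution}

\begin{proposition}\label{prop:outer}
With $\varrho=(|x|^2+|t|)^{1/2}$, we have $|v-p|\le C\varrho^2b(\varrho)$. Every sequence $r\to0$ has a subsequence along which $(v_r-p)/b(r)$ converges to a caloric polynomial $q$, parabolically homogeneous of degree two, with $q_t=1$. The convergence holds in $\|\cdot\|$ and locally uniformly in $\{X\ne0,\ t\le0\}$.
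\end{proposition}

\begin{proof}
We begin with a compactness statement. Suppose that $r_j\to0$, $\e_j\ge b(r_j)$, and $h_j=(v_{r_j}-p)/\e_j$ satisfies
\begin{equation}\label{eq:growth}
|h_j|\le C\varrho^2(1+\varrho)^{1/2}.
\end{equation}
Off the contact set, $|(\partial_t-\Delta)h_j|\le Cr_j|x|^2$. So a subsequence converges locally uniformly off the spine, and in $\|\cdot\|$ by dominated convergence. By (4) and \eqref{eq:growth}, the limit $q$ is a homogeneous caloric polynomial of degree two. Lemmas \ref{lem:slow} and \ref{lem:semi} give
\begin{equation}\label{eq:qprop}
q_t=\lim b(r_j)/\e_j,\qquad D_z^2q\ge-K_0q_t\,\mathrm{Id}.
\end{equation}

Let $\e(r)=\|v_r-p\|$, which tends to zero. We claim that $\e(r)\le Cb(r)$. If not, choose $r_j\to0$ with $\e(r_j)/b(r_j)\to\infty$ and
\[
\e(r)/b(r)\le2\e(r_j)/b(r_j)\quad\text{for }r_j\le r\le r_1.
\]
Put $\e_j=\e(r_j)$. By Lemma \ref{lem:slow}, $\e(Rr_j)\le CR^{1/2}\e_j$ for $1\le R\le r_1/r_j$. By \eqref{eq:monneau}, $\e(Rr_j)\le C\e_j$ for $R\le1$. Together with \eqref{eq:sup} and $r^2\le Cb(r)$, this proves \eqref{eq:growth} for $\varrho r_j\le r_1/4$. For larger $\varrho$, use $|v_{r_j}-p|\le C\varrho^2$ and $b(r_1/4)\le C\varrho^{1/2}b(r_j)$.

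The limit $q$ has $\|q\|=1$, and by \eqref{eq:qprop} it has $q_t=0$ and $D_z^2q\ge0$. It is even in $y$, so $q=x'\cdot Bx'-(\tr B)y^2$, where the $zz$ block of $B$ is nonnegative. The $\xi\xi$ block of $A$ is positive definite, so $A+\e_jB+C\e_j^2\,\mathrm{Id}\ge0$ for a suitable $C$ and large $j$. Hence there are $p_j\in\mathcal P$ with $\|p_j-p-\e_jq\|\le C\e_j^2$. Letting $r'\to0$ in \eqref{eq:monneau} yields
\[
(1+o(1))\e_j=\|p-p_j\|\le\|v_{r_j}-p_j\|+Cr_j^2=o(\e_j).
\]
This contradiction proves the claim.

The pointwise bound now follows from \eqref{eq:sup}. By Lemma \ref{lem:slow} it implies \eqref{eq:growth} with $\e_j=b(r_j)$ for any $r_j\to0$, and the rest follows from the compactness statement.
\end{proof}

\section{The potential identities}\label{sec:rep}

Put $w=V-p$, and for a function $\phi(x)$ define
\[
\I[\phi]=\int_{\R^n}\lambda_r(x',-1)\,\phi(x',0)\,G(x',0)\,dx'.
\]
If $\phi$ is smooth and grows polynomially together with its derivatives, \eqref{eq:V} gives
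\begin{equation}\label{eq:test}
\tfrac d{d\tau}\langle w,\phi\rangle=\langle w,(L+1)\phi\rangle+\I[\phi]+\langle F,\phi\rangle.
\end{equation}
We first take the entries of the matrix $\mathcal H(x)=D^2G/G=\frac14x\otimes x-\frac12\mathrm{Id}$, which are annihilated by $L+1$. The Gaussian mean of the Hessian, $H(\tau)=\langle w,\mathcal H\rangle$, therefore satisfies
\begin{equation}\label{eq:Hdot}
\dot H=\I[\mathcal H]+O(e^{-\tau}).
\end{equation}
Our unknowns are
\[
\beta=\tr H,\qquad P=H_{zz}/\beta,
\]
where $H_{zz}$ is the $m\times m$ block of $H$ in the variables $z$. Each limit $q$ in Proposition \ref{prop:outer} has $\Delta q=q_t=1$. Consequently, as $\tau\to\infty$,
\begin{equation}\label{eq:beta}
\beta/b(r)\to1,\qquad H/\beta\text{ is bounded},\qquad h_r-q_\tau\to0,
\end{equation}
where
\[
h_r=\frac{v_r-p}\beta,\qquad q_\tau=t+\frac{x\cdot Hx}{2\beta},
\]
and the convergence is as in that proposition. On the spine at time $-1$ we have $q_\tau=-c$, with
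\[
c=c(z,\tau)=1-\tfrac12z\cdot Pz.
\]
We write $\E$ for the expectation over a centered Gaussian $z\in\R^m$ with covariance $2\,\mathrm{Id}$.

For $k=1$ we need two more test functions, which are singular on the spine. Let
\[
\zeta=\tfrac14|X|^2,\qquad\psi=\tfrac14|z|^2-\tfrac m2,\qquad\beta_1=\langle w,\zeta-1\rangle,\qquad\beta_2=\langle w,\psi\rangle.
\]
Then $\beta=\beta_1+\beta_2$ and $\beta_2=\beta\tr P$. Define
\[
\Phi_1=(1-\zeta)(1-\gamma-\log\zeta)-2,\qquad\Phi_2=-(\gamma+\log\zeta)\psi,\qquad\alpha_i=\langle w,\Phi_i\rangle.
\]
Let $\nu(z)\ge0$ be the restriction of $V$ to the spine. It is also the restriction of $w$.

\begin{lemma}\label{lem:log}
If $k=1$, then $\alpha_1,\alpha_2=o(\beta)$ and
\[
\dot\alpha_1=-\E[\nu]-\beta_1+\I[\Phi_1]+O(e^{-\tau}),\qquad
\dot\alpha_2=-\E[\nu\psi]+\beta_2+\I[\Phi_2]+O(e^{-\tau}).
\]
\end{lemma}

\begin{proof}
For $X\in\R^2$ we have $L\log\zeta=4\pi\delta_0(X)-1$ and $|\nabla\zeta|^2=\zeta$. Also $(L+1)(1-\zeta)=(L+1)\psi=0$. Thus
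\[
(L+1)\Phi_1=-4\pi\delta_0(X)+1-\zeta,\qquad(L+1)\Phi_2=(1-4\pi\delta_0(X))\psi.
\]
The planar Gaussian equals $1/(4\pi)$ at the origin, so the identities follow from \eqref{eq:test}. To justify this, replace $\log\zeta$ by $\log(\zeta+\e)$, integrate in $\tau$, and let $\e\to0$. The limit is legitimate because $w$ is continuous, $\lambda_r$ is bounded, and $\log|\xi|$ is locally integrable.

Under $G\,dx$ the variable $\zeta$ has density $e^{-\zeta}$. We have
\[
\int_0^\infty e^{-\zeta}\log\zeta\,d\zeta=-\gamma,\qquad\int_0^\infty(1-\zeta)^2e^{-\zeta}\log\zeta\,d\zeta=1-\gamma.
\]
These formulas and symmetry show that $\Phi_1$ and $\Phi_2$ are orthogonal to all entries of $\mathcal H$. Since $q_\tau(\cdot,-1)$ is a linear combination of those entries, \eqref{eq:beta} gives $\alpha_i=o(\beta)$.
\end{proof}

\section{Potential estimates on the ice}\label{sec:pot}

To evaluate $\I$ we must resolve the inner scale. In Section \ref{sec:app} we construct a stationary solution $Z(X)$ of \eqref{eq:v}, with $f=0$ and contact set $E$. Its density $\lambda^Z$ is continuous, and positive in the interior of $E$. As $|X|\to\infty$,
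\begin{equation}\label{eq:Zfar}
Z-p=\begin{cases}-I_0+o(1),&k\ge2,\\-a_1\log|X|+O(1),&k=1.\end{cases}
\end{equation}
The total mass $M=\int\lambda^Z$ equals $4|S^k|/N$ if $k\ge2$, and $2\pi a_1$ if $k=1$. For $s>0$ the solution $Z_s(X)=sZ(X/\sqrt s)$ has contact set $\sqrt s\,E$, density $\lambda^{Z_s}$ and mass $Ms^{N/2}$. We put $\lambda^{Z_0}=0$.

\subsection{The inner scale}

For large $\tau$ define a small number $\rho=\rho(\tau)$ by
\begin{equation}\label{eq:rho}
\beta=I_0\rho^2\quad(k\ge2),\qquad\qquad\beta=\tfrac12a_1\rho^2\ell,\quad\ell=\log\frac{16e^{-\gamma}}{\rho^2}\quad(k=1).
\end{equation}
Let $\eta=1/|\log\beta|$. By \eqref{eq:Zfar}, for fixed $s,R>0$ the function $(Z_{s\rho^2}-p)/\beta$ is bounded on $\{|X|\le R\}$, and
\begin{equation}\label{eq:match}
(Z_{s\rho^2}-p)/\beta\to-s\quad\text{uniformly on }\{\eta\le|X|\le R\}.
\end{equation}
The outer expansion holds in the same region.

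\begin{lemma}\label{lem:eta}
For every $R$, $h_r-q_\tau\to0$ uniformly on $Q_R\cap\{|X|\ge\eta\}$.
\end{lemma}

\begin{proof}
We may pass to a sequence along which $q_\tau\to q$. As $h_r$ is bounded in $Q_{2R}$, contact points there satisfy $p\le C\beta$, and so
\begin{equation}\label{eq:tube}
|X|\le C_3\sqrt\beta.
\end{equation}
Let $\hat h$ solve $(\partial_t-\Delta)\hat h=f_r/\beta$ in $Q_{2R}$, with $\hat h=h_r$ on the parabolic boundary. Then $h_r-\hat h$ is bounded, and it is caloric outside the tube \eqref{eq:tube}. The function $\log(4R/|X|)$ is superharmonic since $N\ge2$. Therefore
\[
|h_r-\hat h|\le C\,\frac{\log(4R/|X|)}{|\log\beta|}\quad\text{outside the tube},
\]
and the right side tends to zero uniformly for $|X|\ge\eta$. In particular $\hat h\to q$ off the spine. The functions $\hat h$ are equicontinuous in $Q_R$, so $\hat h\to q$ uniformly there.
\end{proof}

\begin{proposition}\label{prop:inner}
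Fix $R,\delta>0$, and let $\Sigma(z)=\{|\xi|\le R:\ v_r(\xi,0,z,-1)=0\}$. For large $\tau$ and all $|z|\le R$,
\[
\Sigma(z)\subset\sqrt{c_++\delta}\,\rho E,\qquad\text{and}\qquad\Sigma(z)\supset\sqrt{c-\delta}\,\rho E\quad\text{if }c>\delta.
\]
Moreover, $\rho^{-1}\lambda_r(\rho\xi,z,-1)-\lambda^{Z_{c_+}}(\xi)\to0$ uniformly for $|z|\le R$ and $|\rho\xi|\le R$.
\end{proposition}

\begin{proof}
It suffices to argue along sequences with $q_\tau\to q$ and $z\to z_0$. Let $t_0<0$ be any time at which $s=-q(0,z_0,t_0)$ is positive, and let $0<\e<s$. Choose a backward parabolic cylinder $\mathcal Q$, with top center $(0,z_0,t_0)$, on which $|q+s|<\e/2$. By Lemma \ref{lem:eta} and \eqref{eq:match}, for large $\tau$ the functions
\[
(v_r-Z_{(s-\e)\rho^2})_+\qquad\text{and}\qquad(Z_{(s+\e)\rho^2}-v_r)_+
\]
vanish in $\mathcal Q\cap\{|X|\ge\eta\}$. They are bounded by $C\beta$, and by (1) their heat operators are at most $Cr^2$. By (2), they are at most $C(\beta\eta^2+r^2)$ in the cylinder $\mathcal Q'$ of half the size. This is $o(\rho^2)$, because $c_1r/2\le\beta\le C\rho^2/\eta$. So
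\begin{equation}\label{eq:trap}
Z_{(s+\e)\rho^2}-o(\rho^2)\le v_r\le Z_{(s-\e)\rho^2}+o(\rho^2)\quad\text{in }\mathcal Q'.
\end{equation}

As $\e$ is arbitrary, the blow-ups of $v_r$ at scale $\rho$ about $(0,z,t_0)$ converge locally uniformly to $Z_s$. By (3) their gradients converge too. Hence
\[
\rho^{-1}\lambda_r(\rho\xi,z,t_0)\to\lambda^{Z_s}(\xi)\quad\text{locally uniformly}.
\]
In particular $\lambda_r>0$, and so $v_r=0$, on $\sqrt{s-\e}\,\rho E$. On $\{y=0\}$ outside $\sqrt{s+2\e}\,E$, the function $Z_{s+\e}$ is bounded below by a positive constant. So \eqref{eq:trap} and \eqref{eq:tube} show that the section of the contact set at $(z,t_0)$ lies in $\sqrt{s+2\e}\,\rho E$.

If $q(0,z_0,-1)<0$, we take $t_0=-1$ and are done. Otherwise, since $q_t=1$, we can choose $t_0<-1$ with $s>0$ as small as we like. The contact set and $\lambda_r$ decrease in time, so the bounds at $t_0$ give the conclusion at time $-1$.
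\end{proof}

\subsection{Estimating the integrals}

Put $\mu=(4\pi)^{-N/2}M\rho^N$. If $k=1$, then $\mu=\beta/\ell$.

\begin{lemma}\label{lem:int}
For every polynomial $\phi(X,z)$,
\[
\I[\phi]=\mu\big(\E[c_+^{N/2}\phi(0,z)]+o(1)\big).
\]
If $k=1$ and $K=\log(\rho^2/(4\xi^2))$, then also
\[
\I[K\phi]=\mu\big(\E[c_+(1-\log c_+)\phi(0,z)]+o(1)\big).
\]
\end{lemma}

\begin{proof}
We first bound the tails. Write $\rho_s$ for the value of $\rho$ at scale $s$. By Proposition \ref{prop:inner} there is $r_2>0$ such that, for $s\le r_2$ and $|x'|\le1$, we have $\lambda_s(x',-1)\le C\rho_s$, and $\lambda_s(x',-1)=0$ unless $|\xi|\le C\rho_s\le1/2$. Let $|x'|\le r_2/r$ and $R=\max\{1,|x'|\}$. Monotonicity in time gives
\[
\lambda_r(x',-1)\le\lambda_r(x',-R^2)=R\,\lambda_{Rr}(x'/R,-1).
\]
If this is nonzero, then $|\xi|\le CR\rho_{Rr}\le R/2$, and so $R\le2(1+|z|)$. By Lemma \ref{lem:slow}, \eqref{eq:beta} and \eqref{eq:rho}, we have $\rho_{Rr}\le CR\rho$. Thus, for $|x'|\le r_2/r$,
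\begin{equation}\label{eq:tail}
\lambda_r(x',-1)\le C\rho(1+|z|)^2,\qquad\lambda_r(x',-1)=0\quad\text{unless }|\xi|\le C\rho(1+|z|)^2.
\end{equation}
For $|x'|>r_2/r$ we have $\lambda_r\le C/r$. The Gaussian weight makes the contribution of this region smaller than any power of $r$, hence $o(\mu)$.

In the remaining region, substitute $\xi=\rho\xi'$ and pass to a sequence along which $P$ converges. Proposition \ref{prop:inner} gives pointwise convergence, and \eqref{eq:tail} gives an integrable majorant, even with the factor $\log|\xi'|$. The first formula follows. For the second, $\lambda^{Z_s}=4a_1(s-\xi^2)_+^{1/2}$, and the mean of $-\log(4\xi^2)$ with respect to this density is $1-\log s$.
\end{proof}

We can now state the differential relations. Let $\omega=c^{N/2-1}$ where $c>0$, and $\omega=0$ elsewhere.

\begin{theorem}\label{thm:system}
For every $k\ge1$,
\begin{align}
\dot\beta&=-\tfrac N2\mu\big(\E[\omega]+o(1)\big),\label{eq:ode1}\\
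\dot P&=\frac{N\mu}{2\beta}\Big(P\,\E\big[\omega\,(\mathrm{Id}-\tfrac12z\otimes z)\big]+o(1)\Big).\label{eq:ode2}
\end{align}
If $k=1$, then in addition
\begin{align}
\ell\dot\beta_1+\dot\alpha_1&=-\beta_1-\E[\nu]-\mu\,\E[c_+\log c_+]+o(\mu),\label{eq:ode3}\\
\ell\dot\beta_2-\dot\alpha_2&=-\beta_2+\E[\nu\psi]+\mu\,\E[c_+(\log c_+-1)\psi]+o(\mu).\label{eq:ode4}
\end{align}
\end{theorem}

\begin{proof}
Since $\beta\ge c_1r/2$ and $\beta$ varies slowly, $\beta\ge r^\e$ for every $\e>0$ and small $r$; this follows by iterating $b(2r)/b(r)\to1$. Hence errors $O(\tau e^{-\tau})$ are $o(\mu)$. By \eqref{eq:Hdot} and Lemma \ref{lem:int},
\begin{equation}\label{eq:Hode}
\dot H=\mu\big(\E[c_+^{N/2}\mathcal H(0,z)]+o(1)\big).
\end{equation}
Gaussian integration by parts gives $\E[\phi\,(\frac14z_iz_j-\frac12\delta_{ij})]=\frac12\E[z_j\partial_i\phi]$. With $\phi=c_+^{N/2}$ we find
\[
\dot H_{zz}=-\tfrac N2\mu\big(P\,\E[\tfrac12\omega\,z\otimes z]+o(1)\big).
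\]
The $XX$ block of $\mathcal H(0,z)$ is $-\frac12\mathrm{Id}$, and $\frac12z\cdot Pz=1-c$. So the trace of \eqref{eq:Hode} is \eqref{eq:ode1}, and \eqref{eq:ode2} follows from the quotient rule.

Let $k=1$. On $\{y=0\}$ we have $-\gamma-\log\zeta=\ell+K$, so
\[
\Phi_1=-\ell(\zeta-1)+(1-\zeta)(K+1)-2,\qquad\Phi_2=\ell\psi+K\psi.
\]
For the terms carrying the large factor $\ell$ we use \eqref{eq:Hdot}, which gives $\I[\zeta-1]=\dot\beta_1+O(e^{-\tau})$ and $\I[\psi]=\dot\beta_2+O(e^{-\tau})$. For the other terms we use Lemma \ref{lem:int}. Inserting the results in Lemma \ref{lem:log} gives \eqref{eq:ode3} and \eqref{eq:ode4}.
\end{proof}

\section{ODE analysis}\label{sec:ode}

We start with the matrix $P$, which measures how the width of the ice varies along the spine.

\begin{lemma}\label{lem:P}
The positive part of $P$ tends to zero as $\tau\to\infty$. If $k\ge2$, then $P\to0$.
\end{lemma}

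\begin{proof}
Introduce a new time $\sigma$ by $d\sigma=\frac{N\mu}{2\beta}d\tau$. By \eqref{eq:ode1}, $d\log\beta/d\sigma$ is bounded. Since $\beta\to0$, it follows that $\sigma\to\infty$.

In an eigenbasis of $P$, with eigenvalues $P_i$, the main term in \eqref{eq:ode2} is diagonal with entries
\[
F_i=-P_i\,\mathrm{Cov}\big(\omega,\tfrac12z_i^2\big).
\]
These depend continuously on the eigenvalues. If $P_i>0$, then $\omega$ is a nonincreasing function of $z_i^2$, and it is nonconstant when the other coordinates are small. So the covariance is negative and $F_i>0$. If $P_i<0$ and $N\ge3$, then $\omega$ is nondecreasing in $z_i^2$ and nonconstant, and again $F_i>0$.

The extreme eigenvalues are locally Lipschitz, and almost everywhere they satisfy $dP_i/d\sigma=F_i+o(1)$. Fix $\delta>0$. As $P$ is bounded, at late times the largest eigenvalue grows at a definite rate whenever it exceeds $\delta$. It would then be unbounded, so it is eventually at most $\delta$. If $k\ge2$, the smallest eigenvalue likewise grows at a definite rate while it is below $-\delta$, so it is eventually at least $-\delta$.
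\end{proof}

\begin{theorem}\label{thm:high}
If $k\ge2$, then $\rho=c_A\tau^{-1/(k-1)}(1+o(1))$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:P} gives $\E[\omega]\to1$. By \eqref{eq:rho} and the value of $M$, equation \eqref{eq:ode1} becomes
\[
I_0\dot\rho=-(4\pi)^{-N/2}|S^k|\rho^k(1+o(1)).
\]
That is, $\frac d{d\tau}\rho^{1-k}\to c_A^{1-k}$, and we integrate.
\end{proof}

The case $k=1$ requires the second-order relations.

\begin{theorem}\label{thm:one}
If $k=1$, then $P\to0$ and $\ell=\sqrt{2\tau}+1+o(1)$.
\end{theorem}

\begin{proof}
By \eqref{eq:rho}, $\beta=8a_1e^{-\gamma}\ell e^{-\ell}$. Lemma \ref{lem:P} gives $\E[\omega]\to1$, so \eqref{eq:ode1} reads $(\ell-1)\dot\ell\to1$. Thus
\begin{equation}\label{eq:first}
\ell^2=2\tau(1+o(1)),\qquad\dot\ell=O(1/\ell).
\end{equation}

Let $\bar P$ be obtained from $P$ by replacing its positive eigenvalues with zero, and put $\bar c=1-\frac12z\cdot\bar Pz\ge1$. Since $P-\bar P\to0$, we may replace $c_+$ by $\bar c$ in \eqref{eq:ode3} and \eqref{eq:ode4}. Apply the identities $\E[\phi\psi]=\frac12\E[z\cdot\nabla\phi]=\E[\Delta\phi]$ to $\phi=\bar c(\log\bar c-1)$. They give
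\[
\E[\bar c(\log\bar c-1)\psi]=\E[(\bar c-1)\log\bar c]=\E\big[|\bar Pz|^2/\bar c\big]-\tr\bar P\;\E[\log\bar c].
\]
We absorb the $\alpha_i$ by setting
\[
\tilde\beta_2=\beta_2-\frac{\alpha_2}\ell,\qquad\tilde\beta=\beta+\frac{\alpha_1-\alpha_2}\ell.
\]
As $\alpha_i=o(\beta)$, these differ from $\beta_2$ and $\beta$ by $o(\mu)$. Also $\alpha_i\dot\ell/\ell=o(\mu)$ by \eqref{eq:first}. So \eqref{eq:ode4} and the sum of \eqref{eq:ode3} and \eqref{eq:ode4} become
\begin{align}
\ell\,\tfrac d{d\tau}\tilde\beta_2&=-\tilde\beta_2+\E[\nu\psi]+\mu\,\E\big[|\bar Pz|^2/\bar c\big]-\mu\tr\bar P\;\E[\log\bar c]+o(\mu),\notag\\
\ell\,\tfrac d{d\tau}\tilde\beta&=-\tilde\beta+\E[\nu(\psi-1)]-\mu\,\E[\log\bar c]+o(\mu).\label{eq:tb}
\end{align}
The ratio $\theta=\tilde\beta_2/\tilde\beta$ equals $\tr\bar P+o(1)$, and it satisfies
\[
\ell\tilde\beta\,\dot\theta=\E\big[\nu\,((1-\theta)\psi+\theta)\big]+\mu\,\E\big[|\bar Pz|^2/\bar c\big]+o(\mu).
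\]

For each fixed $R$ we have $c\ge1/2$ on $\{|z|\le R\}$ at late times, and then $\nu=0$ there by Proposition \ref{prop:inner}. So $\psi$ is large wherever $\nu>0$. (If $m=0$, then $\nu=0$.) Since $\theta$ is bounded and $\theta\le o(1)$, at such points $(1-\theta)\psi+\theta\ge\psi/2$ and $0\le\psi-1\le\psi$. Put $J=\E[\nu\psi]/\tilde\beta\ge0$. Using \eqref{eq:first} and the boundedness of $P$, we obtain for some $c_2>0$
\begin{equation}\label{eq:theta}
\dot\theta\ge\frac J{2\ell}+\frac{c_2\theta^2-o(1)}\tau.
\end{equation}

Since $\int^\infty d\tau/\tau=\infty$, \eqref{eq:theta} forces $\liminf\theta\ge0$. Hence $\theta\to0$, which means that $\bar P\to0$ and $P\to0$. Integrating \eqref{eq:theta} over $[T,2T]$ now gives $\int_T^{2T}J\,d\tau=o(\sqrt T)$. Summing over dyadic intervals,
\begin{equation}\label{eq:J}
\int_{\tau_0}^\tau J=o(\sqrt\tau).
\end{equation}

Finally, define the large number $\tilde\ell$ by $\tilde\beta=8a_1e^{-\gamma}\tilde\ell e^{-\tilde\ell}$. Then $\tilde\ell=\ell+o(1/\ell)$. Since $\E[\log\bar c]\to0$, equation \eqref{eq:tb} gives
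\[
(\tilde\ell-1)\,\tfrac d{d\tau}\tilde\ell=1+O(J)+o(\tau^{-1/2}).
\]
By \eqref{eq:J}, $(\tilde\ell-1)^2=2\tau+o(\sqrt\tau)$. Taking square roots completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:temp}]
For $k=1$ we have $\rho=4e^{-\gamma/2}e^{-\ell/2}$. So Theorems \ref{thm:high} and \ref{thm:one} give, for all $k$,
\[
r\rho=(1+o(1))\,g(r^2),\qquad\beta=(1+o(1))\,\Theta(r).
\]
Since $P\to0$, we have $c\to1$ locally uniformly in $z$. Proposition \ref{prop:inner} with $r=\sqrt t$ then proves Theorem \ref{thm:main} with the restriction $|\xi|<r_0$ replaced by $|\xi|\le R'\sqrt t$, for any fixed $R'$. By \eqref{eq:quad}, if $r_0$ and $t$ are small, a contact point with $|\xi|<r_0$ and $|z|\le R\sqrt t$ satisfies $|\xi|^2\le|z|^2+t$. So it is enough to take $R'=R+1$.

The statements about $U_t$ follow from Lemma \ref{lem:slow} and \eqref{eq:beta}. Let $\Pi$ be the orthogonal projection onto the variables $X$. Since $P\to0$, \eqref{eq:Hode} and \eqref{eq:ode1} give $\dot H=(\Pi/N+o(1))\dot\beta$, with $\dot\beta<0$. Both $H$ and $\beta$ tend to zero, so integrating to infinity gives $H/\beta\to\Pi/N$. By \eqref{eq:beta}, $h_r\to t+|X|^2/(2N)$. This limit and the bound in Proposition \ref{prop:outer} show that $\sup_{Q_r}|v_0-p|$ is comparable to $r^2\Theta(r)$.
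\end{proof}

\section{Appendix: the stationary solutions}\label{sec:app}

Global solutions of the thin obstacle problem with ellipsoidal contact sets were constructed and classified by S. Eberle and H. Yu \cite{EY}. We record explicit formulas, since we need the constants.

\subsection{Rank one}
With the branch of $\sqrt{s^2-1}$ that behaves like $s$ at infinity in the upper half-plane, let
\[
Z(\xi,y)=2a_1\operatorname{Re}\int_1^{\xi+i|y|}\sqrt{s^2-1}\,ds.
\]
This function is harmonic off $E=[-1,1]$, zero on $E$, and positive on the rest of $\{y=0\}$. Its density is $\lambda^Z=4a_1(1-\xi^2)_+^{1/2}$, with mass $2\pi a_1$. The expansion $2\sqrt{s^2-1}=2s-s^{-1}+O(|s|^{-3})$ gives \eqref{eq:Zfar}.

\subsection{Higher rank}
Let $k\ge2$. As a function of $(e_1^2,\dots,e_k^2)\in(0,\infty)^k$, the quantity $2I_0+\sum a_ie_i^2$ is strictly convex. It tends to infinity at infinity and at the boundary. Its partial derivatives are $a_i-I_i$, so the system $I_i=a_i$ has exactly one solution.

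For $X\notin E\times\{0\}$ let $s(X)$ be the positive root of $\sum\xi_i^2/(e_i^2+s)+y^2/s=1$, and let $s(X)=0$ on $E\times\{0\}$. Define
\[
Z(X)=p(X)-I_0+\int_{s(X)}^\infty\Big(1-\sum_{i=1}^k\frac{\xi_i^2}{e_i^2+s}-\frac{y^2}s\Big)\frac{ds}{D(s)}.
\]
The integral is the classical exterior potential of a homogeneous ellipsoid with one semi-axis set to zero \cite[Chapter VII]{K}. It is continuous, harmonic off $E\times\{0\}$, and vanishes at infinity, which gives \eqref{eq:Zfar}. Since $I_i=a_i$,
\[
Z(\xi,0)=\int_0^{s(X)}\Big(\sum_{i=1}^k\frac{\xi_i^2}{e_i^2+s}-1\Big)\frac{ds}{D(s)}.
\]
This is zero on $E$ and positive elsewhere. The $y$-derivative of the potential is $-2y\int_{s(X)}^\infty ds/(sD(s))$. Over interior points of $E$ we have $y^2/s(X)\to1-\sum\xi_i^2/e_i^2$ as $y\to0$. Therefore
\[
\lambda^Z=\frac8{e_1\cdots e_k}\Big(1-\sum_{i=1}^k\frac{\xi_i^2}{e_i^2}\Big)_+^{1/2},\qquad M=\frac{4|S^k|}N.
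\]
The equilibrium potential of $E$ in $\R^N$ is $I_0^{-1}\int_{s(X)}^\infty ds/D(s)$. So the capacity of $E$, normalized as a Dirichlet integral, is $2|S^k|/I_0$. This gives the capacity of $c_AE$ stated in the introduction.

\end{document}
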